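\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}
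\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Pure point and absolutely continuous spectrum\\ under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every sufficiently large dimension we construct a complete noncompact manifold with positive Ricci curvature whose Laplacian has an orthonormal basis of $L^2$-eigenfunctions. This cannot happen under Euclidean volume growth: on every $\RCD(0,N)$ space with such growth the absolutely continuous spectrum is $[0,\infty)$, and the spectral measure at each point satisfies a sharp entropy inequality. We also show that positive sectional curvature does not exclude $L^2$-eigenfunctions in any dimension $N\ge3$, which answers a question of Yau in the negative.
\end{abstract}

\tableofcontents

\section{Introduction}

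Along a measured Gromov--Hausdorff (mGH) convergent sequence of compact spaces with uniform bounds on the dimension from above and on the Ricci curvature from below, the eigenvalues and eigenfunctions of the Laplacian converge. This is Fukaya's conjecture \cite{Fukaya}, proved in \cite{CC} and extended to $\RCD$ spaces in \cite{GMS}. On noncompact spaces one works instead with the Dirichlet eigenvalues $\lambda_{j,R}$ and the normalized eigenfunctions $\phi_{j,R}$ of the balls $B_R(x)$. Ambrosio and Honda \cite{AH} characterized the balls for which these local data are stable, and showed that only countably many radii have to be excluded.

The local data determine the spectral theory of the whole space. If $p_t$ is the heat kernel, then as $R\to\infty$
\begin{equation}\label{eq:mu}
\sum_j\phi_{j,R}(x)^2\,\delta_{\sqrt{\lambda_{j,R}}}\rightharpoonup\mu_x,\qquad\text{where}\qquad p_t(x,x)=\int_{[0,\infty)}e^{-t\xi^2}\di\mu_x(\xi).
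\end{equation}
The \emph{spectral measure} $\mu_x$ is weakly continuous under pointed mGH convergence \cite{Ding,AHT}. Weak convergence does not distinguish atoms from densities, however, so it leaves a basic question unanswered. Does a curvature bound force the discrete measures in \eqref{eq:mu} to merge into a continuous spectrum, as they do in $\R^N$? In dynamical terms, must waves be able to escape to infinity?

Let $M$ be a complete noncompact manifold with $\Ric\ge0$. As a set, the spectrum of $-\Delta$ is always $[0,\infty)$, by a theorem of Wang \cite{Wang}; see also \cite{LuZhou}. Much less is known about its type. Yau \cite{Yau} asked whether nonnegative sectional curvature excludes $L^2$-eigenfunctions. This was confirmed for rotationally symmetric metrics in \cite{Escobar}, and under assumptions on the exponential map and the decay of curvature in \cite{EF,DG}. Donnelly \cite{Donnelly} treated manifolds having an exhaustion function with pointwise control on its Hessian. These include manifolds with $\Ric\ge0$, Euclidean volume growth and quadratic curvature decay. Under a Ricci bound alone some eigenvalues may occur, for a simple reason.

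\begin{example}\label{ex}
For large $q$ the metric
\[
\di r^2+r^2(1+r^2)^{-1/2}g_{\Sp^q}+(1+r^2)^{-1}\di\vartheta^2
\]
on $\R^{q+1}\times\Sp^1$ has positive Ricci curvature \cite{Nabonnand,Wei}. A nonzero Fourier mode $e^{im\vartheta}$ sees the confining potential $m^2(1+r^2)$, and so contributes only eigenvalues. On functions of $r$, however, $-\Delta$ is equivalent to a Schr\"odinger operator on the half-line with potential $O(r^{-2})$. The absolutely continuous spectrum is therefore still $[0,\infty)$.
\end{example}

One might expect such a radial channel to be always open, since the Bishop--Gromov inequality forbids bottlenecks for the volume. Our main result (Theorem~\ref{thm:pp}) shows that every channel can be closed:
\begin{quote}
\emph{In every sufficiently large dimension there is a complete noncompact manifold $M$ with $\Ric>0$ such that $L^2(M)$ has an orthonormal basis of eigenfunctions of the Laplacian.}
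\end{quote}
The eigenvalues are dense in $[0,\infty)$ and all the measures $\mu_x$ are purely atomic. Each $L^2$-solution of the Schr\"odinger equation stays for all time in a compact set, up to an arbitrarily small error. To our knowledge, no noncompact example with $\Ric\ge0$ was known in which even part of $[0,\infty)$ is missing from the absolutely continuous spectrum.

The example is collapsed at infinity, and our second result (Theorem~\ref{thm:ac}) says that this is unavoidable:
\begin{quote}
\emph{On every $\RCD(0,N)$ space with Euclidean volume growth, the absolutely continuous spectrum of $-\Delta$ is $[0,\infty)$.}
\end{quote}
Neither curvature decay nor uniqueness of the tangent cone at infinity is required. The statement is also quantitative. On a smooth manifold with asymptotic volume ratio $\theta>0$, let $\rho_x$ be the density of the absolutely continuous part of $\mu_x$ with respect to the spectral measure of $\R^N$. Then
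\begin{equation}\label{eq:intro}
\frac2\pi\int_0^\infty\log\rho_x(\xi)\,\frac{\kappa\di\xi}{\xi^2+\kappa^2}\ \ge\ \log\theta\qquad\text{for all $x\in M$ and $\kappa>0$}.
\end{equation}
As an application, the convergence of spectral measures improves from weak convergence to local convergence in total variation when $\theta\to1$ (Corollary~\ref{cor:tv}).

Finally, the answer to Yau's question is negative in its original setting too. For every $N\ge3$ there is a complete metric on $\R^N$ with \emph{positive sectional curvature} which carries $L^2$-eigenfunctions (Theorem~\ref{thm:sec}).

Let us describe the main example. It is a warped product of a large-dimensional sphere over a chain of larger and larger rotationally symmetric $n$-dimensional chambers. Each chamber ends in a thin neck, which is attached to the next chamber at a point \emph{away from its centre}. The warping function increases through the necks, so they are not bottlenecks for the volume. As in Example~\ref{ex}, only radial waves can cross a neck. A radial wave entering a chamber through its neck is focused at the centre and returns, almost without meeting the place where the previous chamber is attached. Thus the last channel is nearly closed as well. The leak is polynomially small, with an exponent proportional to $n$. In each symmetry class the number of states grows with an exponent independent of $n$, and for large $n$ this leads to localization.

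Several ingredients come from earlier work. The use of a warped sphere factor to insert new geometry at a point while keeping a Ricci lower bound appears in \cite{HNW}, and formula \eqref{eq:time} is a case of the time change formula of \cite{Sturm}. The passage from weak coupling to point spectrum follows the scheme of \cite{SW,Howland,KMP} for Schr\"odinger operators. The idea of detecting absolutely continuous spectrum from the Green function at infinity, or from the wave front, through Szeg\H{o}'s theorem goes back to Krein and is developed in \cite{Denisov,BD}. We combine it with the Cheeger--Yau comparison \cite{CY}. The symmetry argument in Theorem~\ref{thm:sec} is the one used for trapped modes in waveguides \cite{ELV}.

Section~\ref{sec:pre} contains two lemmas from operator theory and the geometric facts we need. We treat Euclidean volume growth in Section~\ref{sec:ac}, the main example in Section~\ref{sec:pp}, and positive sectional curvature in Section~\ref{sec:sec}. These three sections are independent of each other.

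\section{Notation and preliminary results}\label{sec:pre}

We write $H=-\Delta\ge0$, and $1_Z(A)$ for the spectral projection of a self-adjoint operator $A$ associated with a Borel set $Z$. Hilbert spaces are separable, and ``null'' refers to Lebesgue measure. The first lemma confines the continuous spectrum of an almost block diagonal operator to a null set which depends only on the blocks.

\begin{lemma}[Weakly coupled blocks]\label{lem:blocks}
Let $0\le A\le1$ be self-adjoint, and let $\Pi_k$ be orthogonal projections increasing strongly to the identity. Put $Q_k=\Pi_{k+1}-\Pi_k$, and let $A_k=Q_kAQ_k$ act on the range of $Q_k$. Assume that
\[
\|\Pi_kA(1-\Pi_k)\|\le\epsilon_k,\qquad\Tr(\Pi_kA\Pi_k)\le T_k,
\]
and that $\delta_k\downarrow0$ satisfies $\sum_k(\epsilon_k+\epsilon_{k+1})/\delta_k<\infty$ and $\sum_k\delta_kT_{k+1}<\infty$. Then
\[
Z:=\{E>0:\ \dist(E,\spec A_k)<\delta_k\text{ for infinitely many }k\}
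\]
is null, and the range of $1_{\R\setminus Z}(A)$ is spanned by eigenvectors of $A$.
\end{lemma}

\begin{proof}
For $a>0$, the spectrum of $A_k$ has at most $T_{k+1}/a$ points in $[a,1]$. By the Borel--Cantelli lemma $Z\cap[2a,\infty)$ is null, and hence so is $Z$.

The set $(0,1]\setminus Z$ is the union of the compact sets
\[
J_m=\{E\in[1/m,1]:\ \dist(E,\spec A_k)\ge\delta_k\text{ for all }k\ge m\}.
\]
It suffices to prove that $P=1_{J_m}(A)$ has finite rank. We use the following estimate from \cite{BDM}: if the spectra of two bounded self-adjoint operators $S,S'$ are at distance at least $\delta$, then $\|X\|\le C\delta^{-1}\|SX-XS'\|$ for all bounded $X$, with an absolute constant $C$. Since
\[
A_k(Q_kP)-(Q_kP)A=-Q_kA(1-Q_k)P,
\]
this estimate, with $S'$ the restriction of $A$ to the range of $P$, gives $\|Q_kP\|\le C(\epsilon_k+\epsilon_{k+1})/\delta_k$ for $k\ge m$. Summing over $k$, we find that $\Pi_kP\to P$ in norm. Now $\Pi_kA^{1/2}$ is Hilbert--Schmidt and $A\ge1/m$ on the range of $P$, so $\Pi_kP$ is compact. Thus $P$ is a compact projection.
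\end{proof}

A fixed null set can then be removed by spectral averaging. Case (a) below is classical \cite{SW,Howland}, and the same proof covers case (b).

\begin{lemma}[Spectral averaging]\label{lem:av}
Let $H_0\ge0$ be self-adjoint and let $\chi\ge0$ be a bounded operator. For $t\in[0,\tau]$ consider one of the following families:
\begin{itemize}
\item[(a)] $H_t=H_0-t\chi$;
\item[(b)] $H_t=(1+t\chi)^{-1}H_0$, which is self-adjoint for the product $\langle(1+t\chi)\,\cdot\,,\cdot\,\rangle$.
\end{itemize}
If $Z\subset(0,\infty)$ is a null Borel set, then $\chi\,1_Z(H_t)=0$ for almost every $t$.
\end{lemma}

\begin{proof}
Fix a vector $v$. For $\Im z>0$ put
\begin{align*}
K_t&=\chi^{1/2}(H_0-z-t\chi)^{-1}\chi^{1/2},&v_t&=\chi^{1/2}v&&\text{in case (a)},\\
K_t&=z\chi^{1/2}(H_0-z-tz\chi)^{-1}\chi^{1/2},&v_t&=(1+t\chi)^{-1}\chi^{1/2}v&&\text{in case (b)}.
\end{align*}
Let $\sigma_t$ be the spectral measure of $H_t$ at $v_t$, multiplied by the spectral variable $\lambda$ in case (b). In both cases
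\begin{equation}\label{eq:poisson}
\Im\langle K_tv,v\rangle=\int\frac{\Im z}{|\lambda-z|^2}\di\sigma_t(\lambda)\ge0.
\end{equation}
By the resolvent identity, $1-tK_0$ is invertible and $K_t=K_0(1-tK_0)^{-1}$.

For $\epsilon>0$ the bounded operator $L=(K_0+i\epsilon)^{-1}$ satisfies $\Im L\le-c$ for some $c>0$. Hence $F(\zeta)=\langle(L-\zeta)^{-1}v,v\rangle$ is holomorphic near the closed upper half-plane and has nonnegative imaginary part there. At infinity $F(\zeta)=-\|v\|^2/\zeta+O(|\zeta|^{-2})$, so integration over large half-circles gives $\int_\R\Im F=\pi\|v\|^2$. Letting $\epsilon\to0$ and using Fatou's lemma, we obtain
\[
\int_0^\tau\Im\langle K_tv,v\rangle\di t\le\pi\|v\|^2.
\]
By \eqref{eq:poisson}, the measure $\int_0^\tau\sigma_t\di t$ has a bounded Poisson integral, so it is absolutely continuous. Therefore, for almost every $t$, we have $1_Z(H_t)v_t=0$ for all $v$ in a countable dense set. For such $t$, every $u$ in the range of $1_Z(H_t)$ satisfies $\langle\chi^{1/2}u,v\rangle=0$ for all these $v$.
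\end{proof}

\subsection{Heat kernels and finite propagation speed}

We refer to \cite{AH,GMS} for $\RCD$ spaces; the conditions $\RCD(0,N)$ and $\RCD^*(0,N)$ coincide. Let $(X,\sfd,\meas)$ be such a space, with $1<N<\infty$, and put $\omega_N=\pi^{N/2}/\Gamma(1+N/2)$. We say that $X$ has \emph{Euclidean volume growth} if
\[
\theta:=\lim_{r\to\infty}\frac{\meas(B_r(x))}{\omega_Nr^N}>0.
\]
The Bishop--Gromov inequality for spheres then gives
\begin{equation}\label{eq:BG}
\sfd(x,\cdot)_*\meas\ge\theta N\omega_Nr^{N-1}\di r.
\end{equation}
The heat kernel is continuous and positive, and its Gaussian bounds \cite{JLZ} give $p_t\le Ct^{-N/2}$. It follows that $\mu_x([0,\xi])\le C\xi^N$, uniformly in $x$. The spectral measure of $\sqrt H$ at the vector $p_t(x,\cdot)$ is $e^{-2t\xi^2}\mu_x$. The Li--Yau Harnack inequality, proved in this setting in \cite{Jiang}, gives for $0<s<t$
\begin{equation}\label{eq:LY}
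p_t(x,y)\ge a_x(s)\,(4\pi t)^{-N/2}\exp\Big(-\frac{\sfd(x,y)^2}{4(t-s)}\Big),\qquad a_x(s):=(4\pi s)^{N/2}p_s(x,x).
\end{equation}

We shall also use finite propagation speed: $\cos(t\sqrt H)u$ is supported within distance $|t|$ of the support of $u$ \cite{CGT,Sikora}. On a manifold, this function depends only on the metric near that region.

\subsection{Warped products}

Let $(B,g)$ be a Riemannian $n$-manifold and $f>0$ a smooth function on $B$. The Ricci tensor of $g+f^2g_{\Sp^q}$ has no mixed terms. Its horizontal part, and its value on vertical unit vectors, are respectively
\begin{equation}\label{eq:warp}
\Ric_f:=\Ric_g-q\frac{\nabla^2f}{f},\qquad\frac{(q-1)(1-|\nabla f|^2)-f\Delta f}{f^2}.
\end{equation}
Note that $\Ric_f$ does not change when $f$ is multiplied by a constant. If $g=\di r^2+h(r)^2g_{\Sp^{n-1}}$ and $f=f(r)$, the radial and tangential eigenvalues of $\Ric_f$ are
\begin{equation}\label{eq:rad}
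-(n-1)\frac{h''}h-q\frac{f''}f,\qquad(n-2)\frac{1-h'^2}{h^2}-\frac{h''}h-q\frac{h'f'}{hf}.
\end{equation}
If $g=e^{2w}g_0$ and $f=e^{-\beta w}$ with $\beta=(n-2)/q$, the Hessian of $w$ coming from the conformal change cancels the one coming from $f$, and
\begin{equation}\label{eq:time}
\Ric_f=\Ric_{g_0}-(\Delta_{g_0}w)\,g_0-(n-2)(1+\beta)\di w\otimes\di w.
\end{equation}

\section{Absolutely continuous spectrum under Euclidean volume growth}\label{sec:ac}

In this section $X$ is an $\RCD(0,N)$ space with Euclidean volume growth. Fix $x\in X$ and $\kappa>0$. Let $\mu_x'$ be the density of the absolutely continuous part of $\mu_x$, and put
\[
\rho_x(\xi)=\frac{\mu_x'(\xi)}{c_N\xi^{N-1}},\qquad c_N=\frac{N\omega_N}{(2\pi)^N},\qquad\di P_\kappa=\frac2\pi\,\frac{\kappa\di\xi}{\xi^2+\kappa^2}.
\]
Thus $\rho_x\equiv1$ on $\R^N$. The measure $P_\kappa$ is a probability on $(0,\infty)$, and $\int\log\xi\di P_\kappa=\log\kappa$. Let $G=\int_0^\infty e^{-\kappa^2t}p_t(x,\cdot)\di t$ be the Green function of $H+\kappa^2$ with pole $x$.

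\begin{proposition}[Green function and spectral entropy]\label{prop:green}
We have
\[
\liminf_{r\to\infty}\ e^{2\kappa r}\int_{\{\sfd(x,\cdot)>r\}}G^2\di\meas\ \le\ \frac{\pi}{4\kappa^3}\exp\int\log\mu_x'\di P_\kappa.
\]
\end{proposition}

\begin{proof}
Let $\sigma$ be the even measure on $\R$ which equals $\mu_x/2$ on $(0,\infty)$ and has no atom at $0$. Fix an integer $m>N/2$.

Suppose that $F$ is a real even Borel function with $|F(\xi)|\le C(1+|\xi|)^{-m}$. Since $\mu_y([0,\xi])\le C\xi^N$, the vectors $F(\sqrt H)p_t(y,\cdot)$ converge in $L^2$ as $t\to0$, uniformly in $y$. Denote the limit by $F_y$. Then $\|F_x\|_{L^2}=\|F\|_{L^2(\sigma)}$, and $y\mapsto\langle F_y,v\rangle$ is the continuous representative of $F(\sqrt H)v$ for every $v\in L^2$. We shall find many $F$ for which $F_x=G$ outside a ball.

Put $z=(\kappa-i\xi)/(\kappa+i\xi)$, so that $1+z=2\kappa/(\kappa+i\xi)$. Given a real polynomial $Q$ with $Q(0)=1$, let
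\[
\Phi(\xi)=\frac{(1+z)^mQ(z)}{\kappa-i\xi}=O(|\xi|^{-m-1}).
\]
The difference $\Phi-(\kappa-i\xi)^{-1}$ is a real polynomial in $(\kappa+i\xi)^{-1}$ without constant term. Hence $\Phi(\xi)=\int_\R\phi(t)e^{it\xi}\di t$, where $\phi(t)=e^{-\kappa t}$ for $t>0$, and $\phi(t)$ is a real polynomial times $e^{\kappa t}$ for $t<0$.

Take a smooth function $\zeta$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Let $\phi_T(t)=\zeta(t/T)\phi(t)$, with transform $\Phi_T$. Then $\Phi-\Phi_T\to0$ in the Schwartz class as $T\to\infty$. For $r>2T$ define
\[
F(\xi)=\frac{e^{-\kappa r}}\kappa\Re\big(e^{ir\xi}\Phi_T(\xi)\big)=\frac{e^{-\kappa r}}\kappa\int_0^\infty\phi_T(t-r)\cos(t\xi)\di t.
\]
Since $(\xi^2+\kappa^2)^{-1}=\kappa^{-1}\int_0^\infty e^{-\kappa t}\cos(t\xi)\di t$, the difference $(\xi^2+\kappa^2)^{-1}-F(\xi)$ is a superposition of the functions $\cos(t\xi)$ with $0\le t\le r$. Let $v$ be bounded with compact support in $\{\sfd(x,\cdot)>r\}$. By finite propagation speed, the continuous functions $(H+\kappa^2)^{-1}v$ and $F(\sqrt H)v$ agree near $x$. It follows that $G=F_x$ almost everywhere on $\{\sfd(x,\cdot)>r\}$, and therefore
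\[
\kappa^2e^{2\kappa r}\int_{\{\sfd(x,\cdot)>r\}}G^2\di\meas\le\frac12\int|\Phi_T|^2\di\sigma+\frac12\Re\int e^{2ir\xi}\Phi_T^2\di\sigma.
\]
The averages of the last term over long intervals of $r$ tend to zero, because $\sigma(\{0\})=0$. Letting $T\to\infty$, we see that the lower limit in the statement is at most
\begin{equation}\label{eq:szego}
\frac1{2\kappa^2}\int_\R|Q(z)|^2\,\frac{|1+z|^{2m}\di\sigma}{\xi^2+\kappa^2}.
\end{equation}

Szeg\H{o}'s theorem \cite[Chapter 2]{Simon} states that, for a finite positive measure $\nu$ on the unit circle, the infimum of $\int|Q|^2\di\nu$ over polynomials with $Q(0)=1$ is $\exp\int\log\nu'$. Here the last integral and the density $\nu'$ refer to normalized arclength. We apply it to the image under $z$ of the finite measure in \eqref{eq:szego}. This image is invariant under conjugation, so real polynomials suffice. Normalized arclength corresponds to $\kappa\di\xi/(\pi(\xi^2+\kappa^2))$, whence
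\[
\nu'=\frac\pi{2\kappa}\,|1+z|^{2m}\mu_x'(|\xi|).
\]
Since $\log|1+z|$ has mean zero on the circle, the claim follows.
\end{proof}

\begin{theorem}[Absolutely continuous spectrum]\label{thm:ac}
Let $X$ be an $\RCD(0,N)$ space with asymptotic volume ratio $\theta>0$. For every $x\in X$ and all $\kappa,s>0$,
\begin{equation}\label{eq:entropy}
\int\log\rho_x\di P_\kappa\ge\log\theta+2\log a_x(s)-2\kappa^2s.
\end{equation}
In particular $\rho_x>0$ almost everywhere, and the absolutely continuous spectrum of $-\Delta$ is $[0,\infty)$. On a Riemannian $N$-manifold with its volume measure, \eqref{eq:intro} holds.
\end{theorem}

\begin{proof}
Write $d=\sfd(x,y)$. By \eqref{eq:LY} and Laplace's method at $t=d/(2\kappa)$, as $d\to\infty$,
\begin{align*}
G(y)&\ge a_x(s)e^{-\kappa^2s}\int_0^\infty\frac{e^{-\kappa^2t-d^2/4t}}{(4\pi(t+s))^{N/2}}\di t\\
&=(1+o(1))\,\frac{a_x(s)e^{-\kappa^2s}}{2\kappa}\Big(\frac\kappa{2\pi d}\Big)^{(N-1)/2}e^{-\kappa d}.
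\end{align*}
Squaring and using \eqref{eq:BG}, we obtain
\[
\liminf_{r\to\infty}\ e^{2\kappa r}\int_{\{\sfd(x,\cdot)>r\}}G^2\di\meas\ge\theta\,a_x(s)^2e^{-2\kappa^2s}\,\frac\pi{4\kappa^3}\,c_N\kappa^{N-1}.
\]
Proposition~\ref{prop:green} now gives \eqref{eq:entropy}. In particular the spectral measure of the vector $p_1(x,\cdot)$ has an almost everywhere positive density. On a manifold $a_x(s)\to1$ as $s\to0$, which gives \eqref{eq:intro}.
\end{proof}

\begin{remark}
The inequality is sharp. At the vertex of an $N$-dimensional metric measure cone, $\rho_x$ and $a_x$ are both identically $1/\theta$, so \eqref{eq:entropy} becomes an equality as $s\to0$.
\end{remark}

\begin{corollary}[Spectral convergence in total variation]\label{cor:tv}
Let $M$ be a complete $N$-manifold with $\Ric\ge0$ and $\theta>0$, and put
\[
\nu_x=\frac{2\kappa}{\pi(\xi^2+\kappa^2)}\,\frac{\mu_x}{c_N\xi^{N-1}}.
\]
The absolutely continuous part of $\nu_x$ carries at least the fraction $\theta^2$ of its mass. If $\theta\ge1/2$, then $\|\nu_x-P_\kappa\|_{TV}\le C\sqrt{1-\theta}$, with an absolute constant $C$.
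\end{corollary}

\begin{proof}
The function $a_x$ is nondecreasing by \eqref{eq:LY}, and it tends to $1/\theta$ at infinity by \cite{Li}. Thus $p_t(x,x)\le\theta^{-1}(4\pi t)^{-N/2}$. Since $\lambda^{(1-N)/2}(\lambda+\kappa^2)^{-1}$ is the Laplace transform of a nonnegative function, $\nu_x$ has mass at most $1/\theta$. Its absolutely continuous part $\rho_xP_\kappa$ has mass at least $\theta$, by \eqref{eq:intro} and Jensen's inequality. This proves the first claim. Moreover,
\[
\nu_x^{\rm sing}((0,\infty))+\int(\rho_x-1-\log\rho_x)\di P_\kappa\le\theta^{-1}-1-\log\theta.
\]
The second claim follows from $(\sqrt\rho-1)^2\le\rho-1-\log\rho$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{Pure point spectrum with positive Ricci curvature}\label{sec:pp}

Throughout this section we fix
\[
n\ge2500,\qquad q=200(n-2),\qquad\beta=\frac{n-2}q=\frac1{200},\qquad\delta=\frac1{101},\qquad a=1-\delta.
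\]
The constants $C$ may depend on $n$, but not on the scale $R$ or the index $k$. We first construct a single chamber.

\begin{proposition}[The building block]\label{prop:block}
For every sufficiently large $R$ there are a smooth metric $\di r^2+h(r)^2g_{\Sp^{n-1}}$, $0\le r\le L$, on the $n$-sphere and a smooth positive radial function $f$ with the following properties.
\begin{enumerate}
\item[(1)] $\Ric_f>0$ and $|\nabla f|^2+f|\Delta f|\le CR^{-2}$.
\item[(2)] On $\{r\le R\}$ the metric is round of radius $R$, and $f=1$.
\item[(3)] $h=1/R$ on an interval $[r_*-10,r_*+10]$, called the neck, where $r_*-10>R$.
\item[(4)] For some $r_e>r_*+10$, the set $\{r\ge r_e\}$ is isometric to the complement of a ball of radius $R^4/2$ in the round sphere of radius $R^8$. On this set $f$ is a constant $\Lambda\le CR$.
\item[(5)] $L+\max h\le CR^8$, and $W=h^{n-1}f^q$ satisfies $(\sqrt W)''\ge-C\sqrt W$.
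\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the cap.} Choose a smooth function $h_1$ with $h_1(r)=\sin r$ on $[0,1]$, $h_1''<0$ on $(0,2)$, and $h_1$ constant on $[2,\infty)$. Then $h_1\le2$. Choose a smooth nondecreasing $\zeta_1$ with $\zeta_1=0$ on $[0,1]$ and $\zeta_1=1$ on $[3/2,\infty)$. Let $f_1=(1+\eta r\zeta_1(r))^{1/2}$, where $0<\eta\le\delta/2$.

For small $\eta$ both expressions in \eqref{eq:rad} are positive. On $[0,3/2]$ this follows by continuity from the case $\eta=0$. On $[3/2,\infty)$ the radial one is positive because $h_1''\le0$ and $f_1''<0$. The tangential one is positive there because $0\le h_1'\le\cos1$ and $f_1'/f_1\le\eta$. Fix such an $\eta$, and set $h=Rh_1(r/R)$ and $f=f_1(r/R)$ for $r\le2R$.

\emph{Step 2: the tube.} For $r\ge2R$ we use the variable $s=r+R/\eta$, up to $s=R^3$. We keep $f=(\eta s/R)^{1/2}$, and prescribe $\ell=\log h$ as a function of $y=\log s$. Let $y_1$ correspond to $r=2R$. Start from the following continuous piecewise affine function. It is constant until $y_1+20$, and then has slope $-3$ until it reaches the value $-\log R$. It keeps this value until $y=2\log R+20$. It then has slope $5$ until it meets the line $y+\log\delta$, which it follows from there on. The second and fourth corners are at $\frac53\log R+O(1)$ and $\frac{11}4\log R+O(1)$.

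Let $\ell$ be the convolution of this function with an even mollifier supported in $[-10,10]$ and bounded by $1/10$. For large $R$ we have $|\ell'|\le5$, $|\ell''|\le1$ and $\ell\le y+\log\delta$. Hence
\[
h\le\delta s,\qquad|sh'/h|\le5,\qquad|s^2h''/h|\le31.
\]
Moreover $h=1/R$ for $R^2\le s\le2R^2$, which gives (3), and $h=\delta s$ near $s=R^3$. The radial eigenvalue in \eqref{eq:rad}, multiplied by $s^2$, is at least
\[
q/4-31(n-1)=50(n-2)-31(n-1)>0.
\]
The tangential eigenvalue, multiplied by $h^2$, is at least
\[
(n-2)(1-25\delta^2)-31\delta^2-500(n-2)\delta^2>0.
\]

\emph{Step 3: the exit.} On $\{0<t\le\pi R^8\}$ consider $g_0=\di t^2+b(t)^2g_{\Sp^{n-1}}$, where
\[
b(t)=t+\zeta_1(t/R^3)\big(R^8\sin(t/R^8)-t\big).
\]
This metric is flat for $t\le R^3$ and round of radius $R^8$ for $t\ge2R^3$. In between, $\Ric_{g_0}\ge-CR^{-16}$.

Fix a smooth function $\omega_1>0$ which equals $a$ on $(0,2]$, is a multiple of $t^{-10}$ on $[3,\infty)$, and satisfies $-10\omega_1\le t\omega_1'\le0$. Fix a cutoff function $\zeta_2$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put
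\[
\omega(t)=\omega_1(t/R^3)\,\zeta_2(t/R^4),\qquad w(t)=\int_t^\infty\omega(\tau)\frac{\di\tau}\tau,\qquad g=e^{2w}g_0,\qquad f=\Lambda e^{-\beta w},
\]
with $\Lambda$ to be chosen. Note that $0\le w\le C$ for $t\ge R^3$. By \eqref{eq:time},
\[
\Ric_f\ge\Ric_{g_0}+t^{-2}\,\Omega\,g_0,\qquad\Omega:=t\omega'+\omega\Big((n-1)\frac{tb'}b-1-(n-2)(1+\beta)\omega\Big).
\]
Suppose that $t\le R^4/4$. For large $R$ we have $(n-1)tb'/b\ge n-2$. Since $(1+\beta)a=201/202$,
\[
\Omega\ge\omega\Big(\frac{n-2}{202}-11\Big)\ge\omega.
\]
For $t\le2R^3$ the resulting term $at^{-2}\ge aR^{-6}/4$ dominates $CR^{-16}$, and for $t\ge2R^3$ the tensor $\Ric_{g_0}$ is itself positive. If instead $t\ge R^4/4$, then $t^{-2}|\Omega|\le CR^{-18}$ while $\Ric_{g_0}=(n-1)R^{-16}g_0$. Thus $\Ric_f>0$ everywhere.

For $t\le R^3$ the function $e^w$ is a multiple of $t^{-a}$. In the variable $s=te^w/\delta$, which is a multiple of $t^\delta$, we therefore have
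\[
g=\di s^2+\delta^2s^2g_{\Sp^{n-1}},\qquad f=\mathrm{const}\cdot s^{a\beta/\delta}=\mathrm{const}\cdot s^{1/2}.
\]
At $t=R^3$ the value of $s$ lies between $101R^3$ and $CR^3$. We choose $\Lambda$ so that $f=(\eta s/R)^{1/2}$ in this region, which gives $\Lambda\le CR$. The part $\{s\ge R^3\}$ of the present metric then continues the tube smoothly, and (4) holds.

\emph{Step 4: the remaining bounds.} On the cap, $|\nabla f|^2+f|\Delta f|\le CR^{-2}$ by scaling. Where $f=(\eta s/R)^{1/2}$ this quantity is at most $Cf^2/s^2\le CR^{-2}$, and for $t\ge R^3$ it is at most $C\Lambda^2/t^2\le CR^{-4}$. This completes (1). The bounds on $L$ and $h$ are clear. At distance at least $1$ from the two poles, $h'/h$, $h''/h$, $f'/f$ and $f''/f$ are bounded by $C$. Near the poles the metric is round and $f$ is constant, so the last bound in (5) holds there because $n\ge3$.
\end{proof}

We now join the blocks. Fix a large $R_1$, put $R_{k+1}=R_k^8$, and let $\hat B_k$ be the block of scale $R_k$, with warping function $f_k$ and constant $\Lambda_k$. Let $D_k\subset\hat B_k$ be the closed disc $\{r\le r_e+R_k^4/2\}$. For $k\ge2$ choose a point of $\hat B_k$ with $r=R_k/2$ which is fixed by $O(n-1)\subset O(n)$. Let $O_k$ be the open ball of radius $R_k^{1/2}=R_{k-1}^4$ around this point, and put $O_1=\emptyset$.

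By (2) and (4), both $\partial D_{k-1}$ and $\partial O_k$ have wide collars isometric to the collar of a distance sphere of radius $R_{k-1}^4$ in the round sphere of radius $R_k$. We identify these collars $O(n-1)$-equivariantly, and obtain a smooth Riemannian manifold
\[
B=D_1\cup(D_2\setminus O_2)\cup(D_3\setminus O_3)\cup\cdots.
\]
It is diffeomorphic to $\R^n$, since each $D_k\setminus O_k$ with $k\ge2$ is an annulus. It is complete, since a divergent curve crosses all but finitely many necks.

Put $F_k=\Lambda_1\cdots\Lambda_{k-1}$. The functions $F_kf_k$ fit together to a smooth function $f$ on $B$ with $\Ric_f>0$. By induction $F_k\le R_k$, so (1) shows that $|\nabla f|^2+f|\Delta f|$ is bounded on $B$. By \eqref{eq:warp}, for a small constant $c_0>0$ the complete metric
\[
g=g_B+c_0^2f^2g_{\Sp^q}\qquad\text{on }M=B\times\Sp^q
\]
has positive Ricci curvature. It is invariant under $\mathcal G=O(n-1)\times O(q+1)$.

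Write $M_k=(D_k\setminus O_k)\times\Sp^q$, and let $\hat M_k$ be the closed manifold $\hat B_k\times\Sp^q$ with warping function $c_0F_kf_k$. The $10$-neighbourhoods of $M_k$ in $M$ and in $\hat M_k$ are equivariantly isometric. We call a function on $\hat M_k$ \emph{radial} if it is $O(n)$-invariant; it may depend on the $\Sp^q$ variable.

We shall need to perturb $g$ in the first chamber. Call a smooth metric on $M$ \emph{admissible} if it is $\mathcal G$-invariant and equals $g$ outside $\{r<R_1/2\}\subset M_1$. For such a metric, $L^2(M)$ is the orthogonal sum of the $H$-invariant \emph{sectors} $\cH_{i,j}$, $i,j\ge0$. The elements of $\cH_{i,j}$ restrict, on almost every orbit $\Sp^{n-2}\times\Sp^q$, to spherical harmonics of degree $i$ in the first variable and $j$ in the second.

\begin{definition}[Outer subspaces]
Fix a sector $\cH$. For $k\ge2$ let $\cR_k$ be the space of those $u\in\cH$ which vanish on $M_1\cup\dots\cup M_{k-1}$ and agree with a radial function on $M_k\cap\{r<r_*\}$. Let $\Pi_k$ be the orthogonal projection of $\cH$ onto $\cR_k^\perp$.
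\end{definition}

The spaces $\cR_k$ are closed and decrease to $\{0\}$, so the $\Pi_k$ increase to the identity.

We replace $H$ by a bounded operator of finite range. Let $\psi\ge0$ be a nonzero even Schwartz function whose Fourier transform is supported in $[-1,1]$. Put $\varphi(\xi)=\int_\xi^\infty t\psi(t)\di t$, normalized by $\varphi(0)=1$. Then $\varphi$ is an even Schwartz function with Fourier transform supported in $[-1,1]$. Since $\psi$ is analytic, $\varphi'<0$ on $(0,\infty)$ outside a discrete set. Put
\[
A=\varphi(\sqrt H),
\]
so that $0\le A\le1$, and let $\hat A_k$ be the corresponding operator on $\hat M_k$. By finite propagation speed these operators enlarge supports by at most $1$. For $k\ge2$ and $u$ supported in $M_k$, we have $Au=\hat A_ku$ under the identification of the two neighbourhoods of $M_k$.

\begin{proposition}[Almost invariance]\label{prop:inv}
For each admissible metric and each sector there is $C$ such that, for $k\ge2$,
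\[
\|\Pi_kA(1-\Pi_k)\|\le CR_k^{-(n-1)/4},\qquad\Tr(\Pi_kA\Pi_k)\le CR_k^{16}.
\]
The compressions of $A$ to the spaces $\cR_k\ominus\cR_{k+1}$, $k\ge2$, do not depend on the admissible metric.
\end{proposition}

\begin{proof}
The last assertion holds because elements of $\cR_2$ vanish on $M_1$ and $A$ has range $1$.

Put $R=R_k$, $\epsilon=R^{-(n-1)/4}$ and $O=O_k\times\Sp^q\subset\hat M_k$. The ball $O_k$ meets each sphere $\{r=\mathrm{const}\}$ in a set of angular radius at most $CR^{-1/2}$. Hence
\begin{equation}\label{eq:hole}
\|1_Ov\|\le C\epsilon\|v\|\qquad\text{for every radial }v\in L^2(\hat M_k).
\end{equation}
Let $u\in\cR_k$ have norm $1$. We must show that $\dist(Au,\cR_k)\le C\epsilon$. Decompose $u$ orthogonally as $u_1+u_2+u_3$, with all three terms in the sector, as follows:
\begin{itemize}
\item $u_1$ is the restriction to $M_k$ of a radial function $v$ supported in $\{r\le r_*+2\}$;
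\item $u_2$ is supported in $\{r_*\le r\le r_*+2\}\subset M_k$ and has mean zero on the $O(n)$-orbits;
\item $u_3$ is the part of $u$ lying beyond $\{r=r_*+2\}$, including all later chambers.
\end{itemize}
The function $Au_3$ is supported beyond $\{r=r_*\}$, so it belongs to $\cR_k$.

By finite propagation speed, $Au_2$ can be computed with the Dirichlet Laplacian of the neck. There $h=1/R$, so this operator is at least $(n-1)R^2$ on functions with mean zero on the $O(n)$-orbits. Hence $\|Au_2\|\le\varphi(R)\le C\epsilon$.

Finally, \eqref{eq:hole} gives $\|v\|\le2$, as $R_1$ is large. On $\hat M_k$ we have $u_1=v-1_Ov$, and so
\[
\hat A_ku_1=1_{M_k}\hat A_kv+1_O\hat A_kv-\hat A_k(1_Ov).
\]
The function $\hat A_kv$ is radial. The first term on the right therefore belongs to $\cR_k$, and the other two have norm at most $C\epsilon$ by \eqref{eq:hole}. This proves the first estimate.

For the second, note that the range of $\Pi_k$ consists of functions supported in $M_1\cup\dots\cup M_k$. Taking all traces in the given sector, we obtain
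\[
\Tr(\Pi_kA\Pi_k)\le\sum_{l=1}^k\Tr(1_{M_l}A1_{M_l})\le C+\sum_{l=2}^k\Tr\hat A_l.
\]
Here the term $l=1$ is finite because $A$ has a smooth kernel.

To count the eigenvalues at most $\xi^2$ on $\hat M_l$, we separate variables. A spherical harmonic of degree $m$ on $\Sp^{n-1}$ contributes the potential $m(m+n-2)/h^2$, so only the degrees $m\le\xi\max h$ occur. The harmonics of degree $m$ contain each irreducible representation of $O(n-1)$ at most once. Within our sector, each $m$ thus gives a bounded number of copies of one ordinary differential operator, with a bound independent of $m$. After conjugation by $\sqrt W$, property (5) shows that this operator is bounded below by $-\di^2/\di r^2-C$ on $(0,L)$, with Dirichlet conditions because the poles have zero capacity. It therefore has at most $C(1+\xi)L$ eigenvalues not exceeding $\xi^2$. The total count is at most $C(1+\xi)^2R_l^{16}$. Since $\varphi$ decays rapidly, $\Tr\hat A_l\le CR_l^{16}$, and the estimate follows.
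\end{proof}

We can now prove the main result.

\begin{theorem}[Pure point spectrum]\label{thm:pp}
There is a smooth complete metric with positive Ricci curvature on $\R^n\times\Sp^q$ for which $L^2$ has an orthonormal basis of eigenfunctions of the Laplacian. The eigenvalues are dense in $[0,\infty)$. Complete noncompact manifolds with these properties exist in every dimension $N\ge10^6$.
\end{theorem}

\begin{proof}
\emph{Step 1: a null set carries the continuous spectrum.} Enumerate the sectors as $\cH^1,\cH^2,\dots$. In each of them apply Lemma~\ref{lem:blocks}. By Proposition~\ref{prop:inv} we may take
\[
\epsilon_k=CR_k^{-600},\qquad T_{k+1}=CR_k^{128},\qquad\delta_k=R_k^{-300}.
\]
The map $\lambda\mapsto\varphi(\sqrt\lambda)$ is injective, and preimages of null sets under it are null. We obtain null Borel sets $Z_m\subset(0,\infty)$, \emph{independent of the admissible metric}, such that the range of $1_{\R\setminus Z_m}(H)$ in $\cH^m$ is spanned by eigenfunctions. It remains to find an admissible metric with $\Ric>0$ for which $1_{Z_m}(H)=0$ on $\cH^m$ for all $m$.

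\emph{Step 2: one parameter for each sector.} Over a small disc $D$ in the two-dimensional space of principal orbits in $\{r<R_1/4\}\subset M_1$, the metric has the form
\[
\gamma+\alpha_1^2\,g_{\Sp^{n-2}}+\alpha_2^2\,g_{\Sp^q}.
\]
Here $\gamma$ is a metric on $D$, the function $\alpha_2$ is constant, and we may assume $\di\alpha_1\ne0$. For any metric of this form, $H$ acts on $\cH_{i,j}$ over $D$ as
\[
-J^{-1}\operatorname{div}_\gamma(J\nabla\,\cdot\,)+U,\qquad J=\alpha_1^{n-2}\alpha_2^q,\qquad U=\frac{i(i+n-3)}{\alpha_1^2}+\frac{j(j+q-1)}{\alpha_2^2}.
\]
Choose disjoint open discs $D^m$ in a compact subset of $D$. For $\cH^m=\cH_{i,j}$ we define a deformation of the metric supported over $D^m$, using a nonzero function $0\le\chi_m\in C_c^\infty(D^m)$.

If $(i,j)=(0,0)$, replace $\gamma$ by $(1+t\chi_m)\gamma$. Since $D$ is two-dimensional and $U=0$, this replaces $H$ on the sector by $(1+t\chi_m)^{-1}H$, and multiplies the measure by $1+t\chi_m$.

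If $(i,j)\ne(0,0)$, replace $(\alpha_1,\alpha_2)$ by $(e^{q\varsigma}\alpha_1,e^{-(n-2)\varsigma}\alpha_2)$, where $\varsigma$ is a function on $D^m$. This preserves $J$ and changes only $U$. At $\varsigma=0$,
\[
\partial_\varsigma U=-2q\,\frac{i(i+n-3)}{\alpha_1^2}+2(n-2)\,\frac{j(j+q-1)}{\alpha_2^2},
\]
which vanishes at most on one level curve of $\alpha_1$. Choose the support of $\chi_m$ away from this curve. By the implicit function theorem, for small $t$ there is a smooth $\varsigma_t$, vanishing where $\chi_m$ does, which changes $U$ into $U-t\chi_m$. This replaces $H$ on the sector by $H-t\chi_m$.

Let the $m$-th parameter $t_m$ range over $[0,\tau_m]$. We take $\tau_m>0$ so small that the $m$-th deformation has $C^{m+2}$ norm at most $2^{-m}\eta_0$, where $\eta_0>0$ is small. Performing all deformations at once, we obtain for every $\mathbf t\in\prod_m[0,\tau_m]$ a smooth admissible metric $g_{\mathbf t}$ with $\Ric>0$. Let $H_{\mathbf t}$ be its Laplacian, and equip the parameter space with the product of the normalized Lebesgue measures.

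\emph{Step 3: averaging.} Fix $m$ and all parameters other than $t_m$. The supports of the deformations are disjoint, so the restriction of $H_{\mathbf t}$ to $\cH^m$ is one of the two families of Lemma~\ref{lem:av}. Hence
\begin{equation}\label{eq:vanish}
\chi_m1_{Z_m}(H_{\mathbf t})=0\qquad\text{on }\cH^m
\end{equation}
for almost every $t_m$. After the usual unitary identification of the $L^2$ spaces, $H_{\mathbf t}$ is continuous in $\mathbf t$ in the strong resolvent sense, so \eqref{eq:vanish} is a Borel condition. By Fubini's theorem, almost every $\mathbf t$ satisfies it for all $m$. Fix such a $\mathbf t$.

Let $u\in\cH^m$ be in the range of $1_{Z_m}(H_{\mathbf t})$. The function $(x,y)\mapsto(e^{-y\sqrt{H_{\mathbf t}}}u)(x)$ is harmonic on $M\times(0,\infty)$. By \eqref{eq:vanish} it vanishes on the open set $\{\chi_m>0\}\times(0,\infty)$. By unique continuation \cite{Aronszajn} it vanishes identically, so $u=0$. In view of Step 1, every sector is spanned by eigenfunctions. The eigenvalues are dense in the spectrum, which is $[0,\infty)$ by \cite{Wang}.

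For $n=2500$ the dimension is $502100$. Products with round spheres of dimension at least $2$ give the last assertion.
\end{proof}

\begin{remark}
The rescalings $(M,l^2g_{\mathbf t},x)$ converge smoothly to Euclidean space as $l\to\infty$, and their spectral measures are purely atomic. So the assumption on $\theta$ in Corollary~\ref{cor:tv} cannot be replaced by closeness to $\R^N$ in the pointed mGH topology. We have not tried to optimize the dimension in Theorem~\ref{thm:pp}, but the proof does require it to be large. We do not know the smallest dimension in which the conclusion holds.
\end{remark}

\section{Embedded eigenvalues with positive sectional curvature}\label{sec:sec}

Our last example relies on the fact that the first positive eigenvalue of a convex hypersurface can increase when the enclosed body is enlarged. For a thin rod of length $2$ it is close to $\pi^2/4$, while for the unit sphere $\Sp^{N-1}$ it is $N-1$. A convex tube which widens from the first shape to the second therefore traps odd functions.

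\begin{theorem}[Eigenvalues under positive curvature]\label{thm:sec}
For all $N\ge3$ and $l\ge1$ there is a smooth complete metric on $\R^N$ with positive sectional curvature whose Laplacian has at least $l$ linearly independent $L^2$-eigenfunctions.
\end{theorem}

\begin{proof}
Write points of $\R^{N+1}$ as $(y,z)$, where $y=(y_1,y')\in\R\times\R^{N-1}$. For $N\ge4$ let $Q(y)=|y|^2$. For $N=3$ let $Q(y)=y_1^2+y_2^2+by_3^2$, with $b$ large. In both cases the first positive eigenvalue of the hypersurface $\{Q=1\}\subset\R^N$ is at least $3$. For $N=3$ this follows from spectral convergence \cite{CC}. Indeed, as $b\to\infty$ the ellipsoids converge to the double of the unit disc, whose first positive eigenvalue is the Neumann eigenvalue $(j'_{1,1})^2\approx3.39$.

For $\epsilon>0$ and an integer $p\ge2$, define on $\{z>0\}$
\[
S=\frac{1+\epsilon^{-4}|y'|^2}z,\qquad F=\frac Qp+Q^p+S^p,\qquad M=\{F=1\}.
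\]
The Hessian of $S$ in the variables $(y',z)$ is positive definite, so the Hessian of $F$ is positive definite. Thus $\{F\le1\}$ is a closed unbounded convex set, contained in $\{z\ge1\}$. Its boundary $M$ is smooth, complete and diffeomorphic to $\R^N$, and has positive sectional curvature. Let $H^{\rm odd}$ be the restriction of $H$ to functions which are odd in $y_1$.

As $z\to\infty$, $M$ is smoothly asymptotic to the cylinder over $\{Q=c\}$ for some $c\in(0,1)$. Radial projection in $y$ identifies the two ends, commutes with $y_1\mapsto-y_1$, and has bi-Lipschitz constant tending to $1$. On the cylinder, an odd function has mean zero on every cross-section, so its Rayleigh quotient is at least $3$. By the decomposition principle \cite{DL}, the essential spectrum of $H^{\rm odd}$ is contained in $[3,\infty)$.

Choose nonzero $\zeta_1,\dots,\zeta_l\in C_c^\infty((1,2))$ with disjoint supports, and let
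\[
u_m=\sin(\pi y_1/2)\,\zeta_m(\epsilon z).
\]
The Rayleigh quotient of $u_m$ on $M$ is at most $\int_M|Du_m|^2/\int_Mu_m^2$, where $D$ is the gradient in $\R^{N+1}$. As $p\to\infty$, the convex sets $\{F\le1\}$ converge locally to $K=\{Q\le1,\ S\le1\}$. Their boundary area measures therefore converge weakly, and the last ratio tends to the corresponding ratio on $\partial K$.

In the slab $1\le\epsilon z\le2$, the set $\partial K$ contains the product
\[
\{|y_1|\le1-C\epsilon^3\}\times\{(y',z):\ |y'|=\epsilon^2\sqrt{z-1}\}.
\]
The rest of $\partial K$ in this slab has relative area $O(\epsilon^{3/2})$. Consequently, as $\epsilon\to0$, the ratio on $\partial K$ tends to
\[
\frac{\pi^2}4\,\frac{\int_{-1}^1\cos^2(\pi t/2)\di t}{\int_{-1}^1\sin^2(\pi t/2)\di t}=\frac{\pi^2}4<3.
\]
Choose first $\epsilon$ small and then $p$ large. The $u_m$ are then odd functions with disjoint compact supports and Rayleigh quotients less than $3$. By the min-max principle, $H^{\rm odd}$ has at least $l$ eigenvalues below its essential spectrum, counted with multiplicity.
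\end{proof}

\begin{remark}
These eigenvalues are positive, since the volume is infinite, and they are embedded in the spectrum $[0,\infty)$ of the full Laplacian. The examples have linear volume growth. Our results leave open Yau's question for surfaces, and the question whether any singular spectrum can occur on a smooth manifold with $\Ric\ge0$ and Euclidean volume growth.
\end{remark}

\end{document}
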